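# Sharp exponents for proper $L^p$-actions of groups acting on hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chatterji, Dahmani, Haettel and Lécureux constructed proper affine isometric actions on $L^p$-spaces from an invariant non-collapsing measure of finite entropy on a locally compact hyperbolic space. We show that finiteness of the critical exponent of the group suffices, with no measure and no local compactness. For geometrically finite actions we lower the threshold for $p$ to the normalised critical exponent, and also to the conformal dimension of the limit set. We then prove that these last thresholds are optimal: for $2\le n\le7$, every affine isometric action of $\mathrm{Sp}(n,1)$ on an $L^p$-space with $p<4n+2$ has bounded orbits.

## 1. Introduction

An *$L^p$-action* is a continuous affine isometric action on a real $L^p$-space of a standard $\sigma$-finite measure, with $1\le p<\infty$.

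Let $X$ be a geodesic space which is $\delta$-hyperbolic for some $\delta>0$, meaning that Gromov products satisfy $(x|y)_z\ge\min\{(x|x')_z,(x'|y)_z\}-\delta$. Put
$$\varepsilon=(\log 2)/\delta .$$
For CAT$(-1)$ spaces one can take $\varepsilon=1$ [NS].

Let $G$ be a second countable locally compact group with left Haar measure $m$, acting continuously and isometrically on $X$. Fix $o\in X$, and write $|g|=d(o,go)$ and $B_r=\{g:|g|\le r\}$. We assume that the action is proper, that is, each $B_r$ is compact. Its *critical exponent* is
$$\omega=\limsup_{r\to\infty}\tfrac1r\log m(B_r).$$
A Borel measure $\nu$ on $X$ is *non-collapsing* if $\inf_x\nu(B(x,C_0))>0$ for some $C_0$. Its *entropy* is $h=\limsup_r\frac1r\log\nu(B(o,r))$. We will see that $\omega\le h$.

### Previous results

* Chatterji, Dahmani, Haettel and Lécureux [CDHL] obtain a proper $L^p$-action for $p>\max(1,h/\varepsilon)$, when $X$ is locally compact and carries a $G$-invariant non-collapsing Radon measure of entropy $h$.
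* For hyperbolic groups, after Yu [Yu] and Nica [Ni], the best bound is Bourdon's [Bou]: any $p$ above the Ahlfors regular conformal dimension of the boundary works. Cave and Dreesen [CaD] extended this to locally compact hyperbolic groups.
* For relatively hyperbolic groups with suitable peripheral subgroups, Chatterji–Dahmani and Guentner–Reckwerdt–Tessera obtain proper actions for sufficiently large $p$; see [CD].
* Let $p_G$ and $p'_G$ be the infima of the $p$ for which $G$ has an unbounded, respectively proper, $L^p$-action. Computing them is a problem going back to Gromov; see [MS]. For $G=\mathrm{Sp}(n,1)$, $n\ge2$, the bounds recorded by Marrakchi and de la Salle [MS], and the best I know of, are $2<p_G=p'_G\le4n+2$. The lower bound is due to Fisher and Margulis, and the upper bound to Pansu [Pa] and Cornulier–Tessera–Valette [CTV]. Pansu's vanishing theorem below $4n+2$ concerns only the regular representation.

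### New results

Let $\Lambda\subset\partial X$ be the limit set. Its *conformal dimension* $Q(\Lambda)$ is the infimum of the Assouad dimensions of the metrics on $\Lambda$ that are power-quasisymmetric to a visual metric. For non-elementary hyperbolic groups this is the Ahlfors regular conformal dimension; see [GZ, §2]. Geometric finiteness is recalled in §2.5.

**Theorem A.** *Let $G$ and $X$ be as above, and let $1\le p<\infty$. Then $G$ has a proper $L^p$-action, on $\ell^p$ if $G$ is discrete, in each of the following cases.*

* (a) *$p>2\omega/\varepsilon$.*
* (b) *$p>h/\varepsilon$, where $h$ is the entropy of any non-collapsing measure, invariant or not.*
* (c) *$p>\omega/\varepsilon$, and the action has quasiconvex orbits or is geometrically finite.*
* (d) *$p>Q(\Lambda)$, and the action is non-elementary and geometrically finite.*

Part (b) contains the theorem of [CDHL]. Part (a) removes its hypotheses on the size of $X$, and part (c) lowers its exponent. Part (d) extends Bourdon's bound to actions with cusps. For example, a discrete isometry group of a Hadamard manifold of curvature $\le-1$ acts properly on $\ell^p$ for $p>\max(1,2\omega)$, whatever the dimension and with no pinching.

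The second result bounds how far such theorems can go. Put
$$P_n=4n+2\quad(2\le n\le7),\qquad P_n=\frac{22n-4+4\sqrt{10(n+8)(n-1)}}9\quad(n\ge8).$$

**Theorem B.** *Let $G$ be $\mathrm{Sp}(n,1)$, $n\ge2$, or a lattice in it. Every $L^p$-action of $G$ with $p<P_n$ has bounded orbits. Consequently*
$$p_G=p'_G=4n+2\qquad\text{for }2\le n\le7,$$
*and $0.96\,(4n+2)<p_G\le4n+2$ for every $n\geq 2$.*

A cocompact lattice acting on quaternionic hyperbolic space has $\varepsilon=1$ and $\omega=h=Q(\Lambda)=4n+2$. So **the thresholds in (b), (c) and (d) cannot be multiplied by any constant smaller than $1$**. Theorem B and (d) also show that, for $2\le n\le7$, every infinite hyperbolic quotient of a lattice in $\mathrm{Sp}(n,1)$ has conformal dimension at least $4n+2$.

I do not know whether the factor $2$ in (a) is needed, and I do not obtain the exact value of $p_G$ for $n\ge8$.

Section 2 proves Theorem A. Sections 3 and 4 prove Theorem B and have their own notation.

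## 2. Proof of Theorem A

As in [Yu, CDHL], our cocycles compare the directions in which a third point sees $o$ and $go$. As in [Bou], they take values in multiples of the regular representation, so the auxiliary choices need not be equivariant. The letter $C$ denotes constants that may change from line to line. A set is *$R$-separated* if its distinct points are at distance $>R$.

In case (b), put $R_0=2C_0+1$. By disjointness of balls,
$$\text{every $R_0$-separated subset of }B(o,r)\text{ has at most }C\,\nu(B(o,r+C_0))\text{ points.}\tag{2.1}$$
Applied to a maximal such subset of $Go\cap B(o,r)$, this gives $m(B_r)\le C\,m(B_{R_0})\,\nu(B(o,r+C_0))$. Hence $\omega\le h$. In particular $\omega<\varepsilon p$ in cases (a), (b) and (c).

### 2.1. An auxiliary metric

**Lemma 1.** *There are a set $X_0\subset X$ containing $Go$, a pseudometric $d'$ on $X_0$ with Gromov product $(\cdot|\cdot)'$, and constants $L\ge1$ and $0<s_0<p$, such that:*

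* (M1) $L^{-1}(x|y)_z-L\le(x|y)'_z\le L(x|y)_z+L$ *for all $x,y,z\in X_0$;*
* (M2) $e^{-(x_0|x_N)'_z}\le4\sum_{i=1}^Ne^{-(x_{i-1}|x_i)'_z}$ *for all $N\geq1$ and $z,x_0,\dots,x_N\in X_0$;*
* (M3) $\sup_{x\in Go}\int_Ge^{-s_0d'(x,ko)}\,dm(k)<\infty$.

*In cases (a)–(c), $X_0=X$ and $d'=\varepsilon d$. In case (d), $X_0$ is the union of $Go$ and all rays from $o$ to $\Lambda$.*

Taking $x=y$ in (M1) shows that $d'$ is quasi-isometric to $d$.

*Proof.* In cases (a)–(c), (M1) is clear, and (M3) holds for $\omega/\varepsilon<s_0<p$. The kernel $\rho(x,y)=e^{-\varepsilon(x|y)_z}$ satisfies $\rho(x,y)\le2\max\{\rho(x,x'),\rho(x',y)\}$. For $x_0\ne x_N$, (M2) is Frink's chain inequality for such kernels [Fr]. For $x_0=x_N$, use $\rho(x_0,x_0)\le\rho(x_0,x_1)$.

In case (d), choose a metric $\varrho$ on $\Lambda$, power-quasisymmetric to a visual metric, of Assouad dimension less than some $q<p$. The Bonk–Schramm cone over $(\Lambda,\varrho)$ consists of the pairs $x=(\xi_x,t_x)\in\Lambda\times(0,\operatorname{diam}\Lambda]$, with metric
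$$d'(x,y)=2\log\frac{\Delta(x,y)}{\sqrt{t_xt_y}},\qquad \Delta(x,y)=\varrho(\xi_x,\xi_y)+\max(t_x,t_y).$$
Since the action is non-elementary, every orbit point is within bounded distance of a line with endpoints in $\Lambda$, hence of a ray from $o$ to $\Lambda$. So $X_0$ is a visual hyperbolic space with boundary $\Lambda$.

We use three results of [BS, §§5, 7, 8]. A visual hyperbolic space is roughly similar to the cone over its boundary. A power quasisymmetry induces a quasi-isometry of cones. Such a quasi-isometry distorts Gromov products at most affinely. Pulling $d'$ back to $X_0$ therefore gives (M1).

For (M2) we follow the sphericalisation argument of Bonk and Kleiner [BK]. The kernel $\Delta$ satisfies the triangle inequality. With $W=\Delta(\cdot,z)$, we have
$$e^{-(x|y)'_z}=t_z\frac{\Delta(x,y)}{W(x)W(y)}\ge t_z\Big|\frac1{W(x)}-\frac1{W(y)}\Big|.$$
Assume $W(x_0)\le W(x_N)$. If all $W(x_i)\le2W(x_0)$, then (M2) follows from the triangle inequality. Otherwise the sum in (M2) is at least $t_z/(2W(x_0))$, while the left side is at most $2t_z/W(x_0)$.

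Finally, $d'(x,y)\le r$ implies $|\log(t_y/t_x)|\le r$ and $\varrho(\xi_x,\xi_y)\le e^rt_y$. Apply the Assouad bound at each dyadic scale of $t_y$. It shows that a ball of radius $r$ in the cone is covered by $C(1+r)e^{qr}$ sets of uniformly bounded diameter. Each contains the image of $ko$ for boundedly many $k$. This gives (M3) for $q<s_0<p$. ∎

Fix $s\in(s_0,p)$, with $\varepsilon s>2\omega$ in case (a) and $\varepsilon s>h$ in case (b). For $z\in X_0$ put
$$\Phi(z)=\int_Ge^{-s\,d'(z,k^{-1}o)}\,dm(k).$$
Either $d'=\varepsilon d$ or $G$ is discrete, so (M3) shows that $\Phi(z)$ is finite.

### 2.2. The basic cocycles

Call $\psi:G\to[0,\infty)$ an *energy* if it is bounded on compact sets and $\psi(g)=\|b(g)\|^p$, where $b$ is a Borel cocycle for the left translation representation on $L^p(G;L^p(G\times\mathbb N))$. A locally bounded countable sum of positive multiples of energies is again an energy: take the $\ell^p$-sum of the cocycles.

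Borel homomorphisms between Polish groups are continuous, so each such cocycle defines an $L^p$-action. It therefore suffices to find a proper energy.

**Lemma 2.** *Fix $R>0$. There are energies $\psi_{z}=\psi_{z,R}$, for $z\in X_0$, and constants $\ell_0$ and $C_\ell$ independent of $z$, such that*
$$\psi_z(g)\le C_\ell\,\Phi(z)\quad\text{if }|g|\le\ell,\tag{2.2}$$
$$\psi_z(g)\ge m\{k:(o|go)_{kz}\le R\}\quad\text{if }|g|\ge\ell_0.\tag{2.3}$$

*Proof.* Let $D_z(x,y)$ be the infimum of the sums in (M2) over all chains from $x$ to $y$. It is symmetric, satisfies the triangle inequality, and obeys
$$\tfrac14e^{-(x|y)'_z}\le D_z(x,y)\le e^{-(x|y)'_z}.$$
When $d'=\varepsilon d$, the function $\log D_z$ is Lipschitz. Thus all the functions below are Borel.

Put $c=\frac18e^{-LR-L}$. Let $\theta(t)=e^{-1/(c-t)}$ for $t<c$, and $\theta(t)=0$ for $t\geq c$. For $A>0$, the function $\log\max(\theta,e^{-A})$ is $A^2$-Lipschitz. Hence
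$$|\theta(t)-\theta(t')|\le A^2|t-t'|\,(\theta(t)+\theta(t'))+e^{-A}.\tag{2.4}$$
For $x\in Go$ define elements of $L^p(G)$ by
$$f_x(k)=e^{-d'(z,ko)}\,\theta(D_z(x,ko)),\qquad F(x)=f_x/\|f_x\|,$$
with $F(x)=0$ if $f_x=0$.

Write $r=d'(z,x)$. By (M3), the function $k\mapsto e^{-d'(z,ko)}$ has norm at most $Ce^r$. There is a constant $r_0\geq1$ such that, if $r\ge r_0$, then $D_z(x,ko)\le c/2$ whenever $d(x,ko)\le1$. For such $r$ we get $\|f_x\|\ge C^{-1}e^{-r}$.

Suppose $y\in Go$ and $d(x,y)\le\ell$. Then $D_z(x,y)\le C_\ell e^{-r}$. For $r\ge r_0$, inequality (2.4) with $A=3r$ gives
$$\|F(x)-F(y)\|\le\frac{2\|f_x-f_y\|}{\max(\|f_x\|,\|f_y\|)}\le36r^2D_z(x,y)+Ce^{-r}\le C_\ell(1+r)^2e^{-r}.$$
The final bound also holds for $r<r_0$, because $\|F\|\le1$.

Define
$$b(g)(k)=F(k^{-1}go)-F(k^{-1}o).$$
Then $b(gg')(k)=b(g)(k)+b(g')(g^{-1}k)$, so $b$ is a cocycle. Put $\psi_z=\|b\|^p$. Since $s<p$, the estimate above gives (2.2).

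If $(x|y)_z\le R$, then $D_z(x,y)\ge2c$, so $f_x$ and $f_y$ have disjoint supports. If also $d(x,y)$ exceeds a suitable $\ell_0$, then one of $x,y$ is at $d'$-distance at least $r_0$ from $z$. In that case $\|F(x)-F(y)\|\ge1$. Taking $x=k^{-1}o$ and $y=k^{-1}go$ gives (2.3). ∎

### 2.3. Reduction to deep geodesics

It suffices to find countably many energies $\psi^j$ such that, on every sequence $g_n\to\infty$, some $\psi^j$ is unbounded. Indeed,
$$\sum_j2^{-j}\big(1+\sup\nolimits_{B_j}\psi^j\big)^{-1}\psi^j$$
is then an energy that is unbounded on every such sequence, and so it is proper.

The *depth* of a point is $\operatorname{dep}(y)=d(y,Go)$. The depth of a segment is the maximal depth of its points. Choose a geodesic $[o,go]$ for each $g$.

If $[o,go]$ has depth less than $M\in\mathbb N$, there are at least $|g|/(2M+3)$ orbit points within $M$ of it which form a $2$-separated set. By (2.3), for large $|g|$,
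$$\psi_{o,M+1}(g)\ge m(B_1)\,|g|/(2M+3).$$
The energies $\psi_{o,M+1}$ thus handle every sequence with a subsequence of bounded depth. This proves the quasiconvex case of (c). It remains to handle sequences for which the depth of $[o,g_no]$ tends to infinity.

### 2.4. Cases (a) and (b)

Call $y$ a *summit* if it is a deepest point of some geodesic joining two orbit points. The set $Y$ of summits is $G$-invariant.

**Lemma 3.** *In cases (a) and (b) there are $R_0>0$ and $\kappa<\varepsilon s$ such that every $R_0$-separated subset of $Y\cap B(o,r)$ has at most $Ce^{\kappa r}$ points.*

*Proof.* In case (b) this follows from (2.1). In case (a), put $t=4\delta+2$. We claim that for each $y\in Y\cap B(o,r)$ there is $x\in Go$ with
$$(o|x)_y\le t,\qquad d(o,x)\le2r+t+1.\tag{2.5}$$
Take a geodesic between orbit points on which $y$ is deepest. If an endpoint is within $t$ of $y$, let $x$ be that endpoint.

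Otherwise let $y_\pm$ be the two points of the geodesic at distance $t$ from $y$. Choose $x_\pm\in Go$ with $d(y_\pm,x_\pm)\le\operatorname{dep}(y)+1$. Since $d(y,x_\pm)\ge\operatorname{dep}(y)$, we have $(y_\pm|x_\pm)_y\ge(t-1)/2>2\delta$. On the other hand,
$$0=(y_-|y_+)_y\ge\min\{(y_-|x_-)_y,\ (x_-|x_+)_y,\ (x_+|y_+)_y\}-2\delta.$$
So $(x_-|x_+)_y\le2\delta$, and hence $(o|x)_y\le3\delta$ for some $x\in\{x_-,x_+\}$. As $\operatorname{dep}(y)\le r$, this proves (2.5).

Fix a maximal $2$-separated subset $\mathcal N$ of $Go$. It has at most $m(B_{r+1})/m(B_1)$ points in $B(o,r)$. Replace $x$ by a point of $\mathcal N$ within distance $2$, and use the standard inequality $d(y,[o,x])\le(o|x)_y+2\delta$. We find that $Y\cap B(o,r)$ lies within a fixed distance of a union of at most $C\,m(B_{2r+C})$ segments, each of length at most $2r+C$. It is therefore covered by $C(1+r)\,m(B_{2r+C})$ balls of a fixed radius. Any $\kappa\in(2\omega,\varepsilon s)$ works. ∎

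Choose a maximal family of orbits $Gz_i\subset Y$ such that points in different orbits are at distance $>R_0$. By Lemma 3 the family is countable. Every summit is within $R_0$ of $Z=\bigcup_iGz_i$. Put
$$m_i=m\{k:d(z_i,kz_i)\le R_0\}\in(0,\infty),\qquad \mu=\sum_im_i^{-1}(k\mapsto kz_i)_*m.$$
Every closed $R_0$-ball centred in $Z$ has $\mu$-measure exactly $1$. Lemma 3 then gives $\mu(B(o,r))\le Ce^{\kappa r}$. Define
$$\psi=\sum_i\frac{\operatorname{dep}(z_i)}{m_i}\,\psi_{z_i,2R_0}.$$
By (2.2), for $|g|\le\ell$,
$$\psi(g)\le C_\ell\int d(o,a)\,e^{-\varepsilon s\,d(o,a)}\,d\mu(a)<\infty.$$
So $\psi$ is an energy.

Let $y$ be a deepest point of $[o,go]$, and choose $k_0$ and $i$ with $d(y,k_0z_i)\le R_0$. The elements $k$ with $d(kz_i,k_0z_i)\le R_0$ form a set of measure $m_i$, and they satisfy $(o|go)_{kz_i}\le2R_0$. For large $|g|$, (2.3) gives
$$\psi(g)\ge\operatorname{dep}(z_i)\ge\operatorname{dep}(y)-R_0.$$
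Together with §2.3, this proves (a) and (b).

### 2.5. Geometrically finite actions

Here $G$ is discrete and $X$ is proper. A point $\xi\in\partial X$ is *parabolic* if its stabiliser $P$ is infinite and contains no loxodromic element. Given a ray $\gamma$ from $o$ to $\xi$, put $\beta(x)=\lim_{t\to\infty}(t-d(x,\gamma(t)))$. Then $|\beta(\pi x)-\beta(x)|$ is bounded uniformly in $\pi\in P$ and $x\in X$.

We use the usual cusp-uniform description of geometric finiteness (see [Bow, §6]) as the definition. There are finitely many parabolic points $\xi_j$, possibly none, with associated data $P_j,\gamma_j,\beta_j$, such that:

* (G1) For each $T$, the points of geodesics between orbit points that lie outside all $G$-translates of the horoballs $\{\beta_j\ge T\}$ have bounded depth.
* (G2) Each $\xi_j$ is a bounded parabolic point: every $k\in G$ can be written $k=\pi a$ with $\pi\in P_j$ and $(ao|\xi_j)_o\le C$.

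Fix $j$ and drop it from the notation. We need four facts, for $t$ larger than a constant $t_0$.

1. If $\pi\in P$ and $|\pi|\le2t$, then $d(\gamma(t),\pi\gamma(t))\le C$.
2. If $\pi\in P$ and $|\pi|\ge2t-2$, then $(o|\pi o)_{\gamma(t)}\le C$.
3. If $k=\pi a$ as in (G2), then $(ko|\gamma(t))_{\pi o}\le C$.
4. A geodesic between orbit points that meets $\{\beta\ge t\}$ passes within $C$ of $P\gamma(t)$.

Since $\beta(\pi o)=O(1)$, the rays $\gamma$ and $\pi\gamma$ merge, up to bounded error, at time $|\pi|/2$ at the midpoint of $[o,\pi o]$. This gives facts 1 and 2.

For fact 3, note that $(\pi^{-1}\gamma(t)|\xi)_o\ge t-C$, whereas $(ao|\xi)_o\le C$. For large $t$, hyperbolicity then bounds $(ao|\pi^{-1}\gamma(t))_o$.

For fact 4, (G2) shows that a ray from $\pi ao$ to $\xi$ passes near $\pi o$ and then follows $\pi\gamma$. Along this ray $\beta$ grows at unit speed, up to bounded error. In particular $\beta\le C$ on $Go$, so the given geodesic contains a point $y$ with $\beta(y)=t$. By thinness of triangles, $y$ is near a ray from one of the two endpoints to $\xi$. Hence $y$ is near some $\pi\gamma(t)$.

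Put $N(t)=\#\{\pi\in P:|\pi|\le2t\}$.

**Lemma 4.** *For infinitely many integers $t\geq t_0$ we have $\Phi(\gamma(t))\le C\,N(t)\,e^{-st/L}$.*

*Proof.* By fact 3 and (M1), we have $d'(\gamma(t),ko)\ge d'(\gamma(t),\pi o)+d'(\pi o,ko)-C$ for $k=\pi a$. Summing and using (M3),
$$\Phi(\gamma(t))\le C\sum_{\pi\in P}e^{-s\,d'(\gamma(t),\pi o)}.\tag{2.6}$$
Each term is at most $Ce^{-st/L}$, because $d(\gamma(t),\pi o)\ge t-C$.

Consider the tails
$$\tau(t)=\sum_{\pi\in P,\ |\pi|>2t}e^{-s\,d'(o,\pi o)}.$$
They are positive, and they decay exponentially because $s>s_0$. So there is $\eta>0$ such that $\tau(t)\le e^{-\eta}\tau(t-1)$ for infinitely many integers $t$. For these $t$ we have $\tau(t)\le C(\tau(t-1)-\tau(t))$.

By fact 2 and (M1), if $|\pi|\ge2t-2$ then
$$d'(\gamma(t),\pi o)=d'(o,\pi o)-d'(o,\gamma(t))+O(1).$$
Hence, for these $t$, the part of (2.6) with $|\pi|>2t$ is at most $C$ times the part with $2t-2<|\pi|\le2t$. There are $N(t)$ terms with $|\pi|\le 2t$, and the lemma follows. ∎

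Fix $R$ larger than the sum of the constants in facts 1 and 4. Summing over the integers given by Lemma 4, set
$$\psi^{(j)}=\sum_tN(t)^{-1}\psi_{\gamma(t),R}.$$
This is an energy by (2.2).

Suppose $|g|\geq\ell_0$ and $[o,go]$ meets a translate of $\{\beta\ge t\}$. By fact 4 it passes near some $k\gamma(t)$. By fact 1 it passes within $R$ of $k\pi\gamma(t)$ for $N(t)$ elements $\pi$. By (2.3), the term of index $t$ in $\psi^{(j)}(g)$ is at least $1$.

Now suppose the depth of $[o,g_no]$ tends to infinity. By (G1), there is $j$ such that, along a subsequence, these segments meet translates of $\{\beta_j\ge T_n\}$ with $T_n\to\infty$. Then $\psi^{(j)}(g_n)$ is unbounded. By §2.3, this proves (c) and (d). ∎

## 3. A Bochner inequality on quaternionic hyperbolic space

From now on $X$ is quaternionic hyperbolic space of real dimension $4n$, $n\ge2$, with sectional curvature in $[-4,-1]$. Let $I_1,I_2,I_3$ be a local frame of its quaternionic structure, and let $I_0=\mathrm{Id}$. The curvature tensor is
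$$-R(Y,Y')Z=\langle Y',Z\rangle Y-\langle Y,Z\rangle Y'+\sum_{i=1}^3\Big(\langle I_iY',Z\rangle I_iY-\langle I_iY,Z\rangle I_iY'-2\langle I_iY,Y'\rangle I_iZ\Big).$$
For an orthonormal basis $(E_l)$ and $i=1,2,3$, it gives
$$\mathrm{Ric}=-4(n+2),\qquad\sum_lR(E_l,I_iE_l)=8nI_i,\qquad\langle R(I_iY,Y)Y,I_iY\rangle=-4|Y|^4.\tag{3.1}$$

Let $p>2$. Let $u$ be a smooth solution of $\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0$ on an open set where $\nabla u\ne0$. Put
$$w=|\nabla u|,\quad e=\nabla u/w,\quad e_\mu=I_\mu e,\quad H=\nabla^2u,\quad T=\operatorname{tr}H,\quad K=\sum_{\mu=0}^3I_\mu^{-1}HI_\mu,$$
and $H_{\mu\nu}=\langle He_\mu,e_\nu\rangle$. Then $\nabla w=He$, and the equation reads $T=-(p-2)H_{00}$. Define
$$V_1=w^{p-1}(H-T)e,\qquad V_2=w^{p-1}(K-T)e,\qquad V_3=w^{p-1}\sum_{i=1}^3(H_{0i}\,e_i-H_{ii}\,e).$$
These vector fields do not depend on the frame, and they are natural under $\mathrm{Sp}(n,1)$. Replacing $u$ by $\lambda u$, with $\lambda\in\mathbb R\setminus\{0\}$, multiplies them by $|\lambda|^p$.

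For $p=2$, the fields $V_1$ and $V_2$ give Bochner's formula and a quaternionic formula of the kind used by Corlette [Co]. The field $V_3$ is the extra ingredient that reaches the sharp exponent.

**Proposition 5.** *For every $p<P_n$ sufficiently close to $P_n$, there are real constants $\alpha,\beta,\gamma$ and $c>0$ such that, for every such $u$, the field $V=\alpha V_1+\beta V_2+\gamma V_3$ satisfies*
$$\operatorname{div}V\ge c\,w^p.$$

### 3.1. The three divergences

We compute at a point, in a frame with $\nabla I_i=0$ at that point. We use the Ricci identity $(\nabla_YH)Z-(\nabla_ZH)Y=R(Y,Z)\nabla u$. With (3.1) it gives $\operatorname{div}(H-T)=-4(n+2)\nabla u$. It also gives
$$\sum_l(\nabla_{E_l}H)I_iE_l=\tfrac12\sum_lR(E_l,I_iE_l)\nabla u=4nI_i\nabla u,$$
where the first equality uses the change of basis $E_l\mapsto I_iE_l$. Therefore
$$\operatorname{div}(K-T)=\big(12n-4(n+2)\big)\nabla u=8(n-1)\nabla u.$$

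For any field $A$ of symmetric endomorphisms,
$$\operatorname{div}(w^{p-2}A\nabla u)=w^{p-2}\big(\langle A,H\rangle+(p-2)\langle Ae,He\rangle+\langle\operatorname{div}A,\nabla u\rangle\big).$$
For $A=H-T$ and $A=K-T$, the trace terms contribute $-T^2-(p-2)TH_{00}=0$. Hence
$$\operatorname{div}V_1=w^{p-2}q_1-4(n+2)w^p,\qquad q_1=|H|^2+(p-2)|He|^2,\tag{3.2}$$
$$\operatorname{div}V_2=w^{p-2}q_2+8(n-1)w^p,\qquad q_2=\langle K,H\rangle+(p-2)\langle Ke,He\rangle.\tag{3.3}$$

For $V_3$, put $Y_\mu=I_\mu\nabla u$. Then $V_3=w^{p-4}\sum_iW_i$, where
$$W_i=\langle HY_0,Y_i\rangle Y_i-\langle HY_i,Y_i\rangle Y_0.$$
We have $\nabla_ZY_\mu=I_\mu HZ$, $\operatorname{div}Y_i=\operatorname{tr}(I_iH)=0$ and $\operatorname{div}Y_0=T$. The third derivatives in $\operatorname{div}W_i$ combine to give $\langle R(Y_i,Y_0)Y_0,Y_i\rangle=-4w^4$. So
$$\operatorname{div}W_i=-4w^4+w^2\big(|He_i|^2-3\langle He_i,I_iHe\rangle-TH_{ii}\big).$$
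Differentiating the factor $w^{p-4}$ as well, we obtain
$$\operatorname{div}V_3=w^{p-2}q_3-12w^p,\tag{3.4}$$
$$q_3=\sum_{i=1}^3\Big(|He_i|^2-3\langle He_i,I_iHe\rangle-TH_{ii}+(p-4)(H_{0i}^2-H_{00}H_{ii})\Big).$$

### 3.2. Block decomposition

Let $\perp$ denote projection, or compression, to the orthogonal complement of $\operatorname{span}(e_0,\dots,e_3)$. This complement has dimension $4n-4$. With $i,j$ ranging over $1,2,3$, set
$$x=H_{00},\qquad y=\tfrac13\sum_i H_{ii},\qquad S=\sum_i H_{0i}^2,\qquad B=\sum_{i,j}(H_{ij}-y\delta_{ij})^2,$$
$$v=(He)^\perp,\qquad v_i=(I_i^{-1}He_i)^\perp,\qquad\bar v=\tfrac13\sum_i v_i,\qquad N=\sum_i|v_i-\bar v|^2.$$
Put $\zeta=(p-1)x+3y$. The equation for $u$ gives $\operatorname{tr}H^\perp=-\zeta$ and $\operatorname{tr}K^\perp=-4\zeta$. Hence
$$|H^\perp|^2\ge\frac{\zeta^2}{4n-4},\qquad\tfrac14|K^\perp|^2\ge\frac{4\zeta^2}{4n-4}.\tag{3.5}$$

The endomorphism $K/4$ is the orthogonal projection of $H$ onto the symmetric endomorphisms commuting with all the $I_i$. Thus $\langle K,H\rangle=|K|^2/4$ and $Ke=(x+3y)e+v+3\bar v$. It follows that
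$$\begin{aligned}
|H|^2&=x^2+3y^2+2S+B+2|v|^2+6|\bar v|^2+2N+|H^\perp|^2,\\
|He|^2&=x^2+S+|v|^2,\\
\langle K,H\rangle&=(x+3y)^2+2|v+3\bar v|^2+\tfrac14|K^\perp|^2,\\
\textstyle\sum_i|He_i|^2&=3y^2+S+B+3|\bar v|^2+N,\\
\textstyle\sum_i\langle He_i,I_iHe\rangle&=\langle Ke-He,He\rangle=3xy-S+3\langle v,\bar v\rangle.
\end{aligned}$$
Substituting these, and $T=-(p-2)x$, gives
$$\begin{aligned}
q_1&=(p-1)x^2+3y^2+p|v|^2+6|\bar v|^2+pS+B+2N+|H^\perp|^2,\\
q_2&=(x+3y)\zeta+p|v|^2+3(p+2)\langle v,\bar v\rangle+18|\bar v|^2+\tfrac14|K^\perp|^2,\\
q_3&=3y^2-3xy-9\langle v,\bar v\rangle+3|\bar v|^2+pS+B+N.
\end{aligned}$$

Assume $\alpha,\beta\ge0$ and $\alpha+\gamma>0$. Then $S$, $B$ and $N$ have positive coefficients in $\alpha q_1+\beta q_2+\gamma q_3$. Discard those terms, use (3.5), and substitute $x=(\zeta-3y)/(p-1)$. This gives
$$\alpha q_1+\beta q_2+\gamma q_3\ge\mathcal M(v,\bar v)+\frac{\mathcal D(\zeta,y)}{p-1},$$
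where
$$\mathcal M=p(\alpha+\beta)|v|^2+\big(3(p+2)\beta-9\gamma\big)\langle v,\bar v\rangle+(6\alpha+18\beta+3\gamma)|\bar v|^2,$$
$$\mathcal D=\Big(\alpha+\beta+\frac{(p-1)(\alpha+4\beta)}{4n-4}\Big)\zeta^2+3\big((p-2)\beta-2\alpha-\gamma\big)\zeta y+3(p+2)(\alpha+\gamma)y^2.$$
By (3.2)–(3.4), the coefficient of $w^p$ in $\operatorname{div}V$ is
$$c=-4(n+2)\alpha+8(n-1)\beta-12\gamma.$$

It now suffices to find $\alpha,\beta\ge0$ and $\gamma>-\alpha$ such that $c=0$ and both $\mathcal M$ and $\mathcal D$ are positive definite. Decreasing $\gamma$ slightly then preserves these strict conditions and makes $c>0$.

### 3.3. The case $2\le n\le7$

Take
$$\alpha=14-2n,\qquad\beta=5n-2,\qquad\gamma=4n^2-8n-8.$$
Then $\alpha\ge0$; this is the only use of $n\le7$. Also $\alpha+\gamma=2(n-1)(2n-3)>0$ and $c=0$.

For $p=4n+2-\tau$,
$$\mathcal M=6(2n+1)(n+4)\,|v+\bar v|^2-\tau\big((\alpha+\beta)|v|^2+3\beta\langle v,\bar v\rangle\big).$$
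On the kernel $\bar v=-v$ of the first term, this equals $\tau(12n-18)|v|^2$. So $\mathcal M$ is positive definite for all small $\tau>0$.

At $p=4n+2$,
$$\mathcal D=\frac{3(14n^2+13n-7)}{2(n-1)}\,\zeta^2+12(n-1)(4n+5)\,\zeta y+24(n^2-1)(2n-3)\,y^2.$$
Its discriminant is
$$-144\,(12n^4+4n^3-30n^2-22n-4).$$
This is negative, since $12n^4+4n^3\ge56n^2>30n^2+22n+4$ for $n\ge2$. So $\mathcal D$ is positive definite for $p$ near $4n+2$.

### 3.4. The case $n\ge8$

The arithmetic–geometric mean inequality for $4n+32$ and $10n-10$ gives $P_n\le4n+2$. Since $(n+8)(n-1)\ge(n+2)^2$ and $4\sqrt{10}>12.6$, we also have
$$P_n>(34.6\,n+21.2)/9>0.96\,(4n+2).\tag{3.6}$$

Take $(\alpha,\beta,\gamma)=(0,3,2n-2)$, so that $c=0$. Then
$$\mathcal M=3p|v|^2+9(p-2n+4)\langle v,\bar v\rangle+6(n+8)|\bar v|^2.$$
This is positive definite exactly when $9(p-2n+4)^2<8p(n+8)$. That condition defines a non-empty open interval of values of $p$, with right endpoint $P_n$. Moreover
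$$\mathcal D/3=\frac{p+n-2}{n-1}\,\zeta^2+(3p-2n-4)\,\zeta y+2(n-1)(p+2)\,y^2.$$
For $2n\le p\le4n+2$ we have $(3p-2n-4)^2\le(5p/2)^2<8(p+n-2)(p+2)$. So $\mathcal D$ is positive definite as well. This proves Proposition 5. ∎

## 4. Proof of Theorem B

Fix $p>2$, $V$ and $c$ as in Proposition 5.

### 4.1. Integrating across the critical set

A weak solution $u\in W^{1,p}_{\rm loc}(X)$ of the $p$-Laplace equation has locally Hölder continuous gradient [To]. By elliptic regularity it is smooth on the open set $\{w>0\}$. Extend $H$, $V_1$ and $V$ by zero outside this set.

**Lemma 6.** *For such $u$ and every $\chi\in C_c^\infty(X)$,*
$$\int\chi^2w^{p-2}|H|^2\le C\int(\chi^2+|\nabla\chi|^2)\,w^p,\tag{4.1}$$
$$c\int\chi^2w^p\le-\int\langle\nabla(\chi^2),V\rangle,\tag{4.2}$$
*where $C$ depends only on $n$ and $p$.*

*Proof.* Let $\eta$ be smooth and non-decreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\eta_\tau=\eta(w/\tau)$. The fields $\chi^2\eta_\tau V_1$ and $\chi^2\eta_\tau V$ are smooth and compactly supported, so their divergences integrate to zero. Note that $|V_1|+|V|\le Cw^{p-1}|H|$.

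For $V_1$, the derivative of the cutoff has a favourable sign:
$$\langle\nabla w,V_1\rangle=w^{p-1}\big(|He|^2+(p-2)H_{00}^2\big)\ge0.$$
Therefore (3.2) gives
$$\int\chi^2\eta_\tau w^{p-2}|H|^2\le4(n+2)\int\chi^2w^p+C\int\eta_\tau|\chi|\,|\nabla\chi|\,w^{p-1}|H|.$$
Absorb the last term by Cauchy–Schwarz and let $\tau\to0$. This proves (4.1).

For $V$, the term containing $\nabla\eta_\tau$ is bounded in absolute value by
$$C\int_{\{\tau\le w\le2\tau\}}\chi^2w^{p-2}|H|^2,$$
which tends to $0$ by (4.1). Also $|V|\le C(w^p+w^{p-2}|H|^2)$ is locally integrable. Proposition 5 now gives (4.2) in the limit. ∎

### 4.2. A cocompact lattice has a fixed point

Let $\Gamma<\mathrm{Sp}(n,1)$ be a torsion-free cocompact lattice. Suppose it acts on $E=L^p(\Sigma)$ by affine isometries $g\cdot f=\pi(g)f+b(g)$. By the Banach–Lamperti theorem, there is a non-singular action of $\Gamma$ on $\Sigma$ such that
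$$(\pi(g)f)(\sigma)=j_g(\sigma)f(g^{-1}\sigma),$$
where $|j_g|^p$ is the Radon–Nikodym derivative. Choose $\chi\in C_c^\infty(X)$ with $\sum_{g\in\Gamma}\chi(g^{-1}x)^2=1$ for all $x$.

**Step 1: a minimiser.** Let $\mathcal U$ be the affine space of equivariant maps $U:X\to E$ that are locally finite sums of smooth real functions times fixed vectors. It is non-empty, since it contains $x\mapsto\sum_g\chi(g^{-1}x)^2\,b(g)$.

Let $\mathcal L$ be the space of measurable families $\theta=(\theta_\sigma)_{\sigma\in\Sigma}$ of $1$-forms on $X$ such that
$$g^*\theta_\sigma=j_g(\sigma)\,\theta_{g^{-1}\sigma}\quad(g\in\Gamma),\qquad\|\theta\|^p=\int_\Sigma\int_X\chi^2|\theta_\sigma|^p<\infty.\tag{4.3}$$
The function $x\mapsto\int_\Sigma|\theta_\sigma(x)|^p$ is $\Gamma$-invariant. So $\|\theta\|^p$ controls its integral over any compact set. Moreover $\mathcal L$ is isometric to $L^p(\mathcal F\times\Sigma;\mathbb R^{4n})$ for a fundamental domain $\mathcal F$, and is therefore reflexive.

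Let $\theta$ be an element of minimal norm in the closure of the affine subspace $\{dU:U\in\mathcal U\}\subset\mathcal L$.

**Step 2: the minimiser is $p$-harmonic.** Along a subsequence of an approximating sequence, $\theta_\sigma$ is an $L^p_{\rm loc}$-limit of exact forms for almost every $\sigma$. So $\theta_\sigma=du_\sigma$ with $u_\sigma\in W^{1,p}_{\rm loc}(X)$.

For $\varphi\in C_c^\infty(X)$ and $f\in E$, vary $\theta$ by the differential of $x\mapsto\sum_g\varphi(g^{-1}x)\pi(g)f$. After unfolding the sum with (4.3), minimality gives
$$\int_\Sigma f(\sigma)\int_X|\theta_\sigma|^{p-2}\langle\theta_\sigma,d\varphi\rangle=0.$$
Let $f$ range over $E$, and $\varphi$ over a countable dense family of test functions. It follows that almost every $u_\sigma$ is a weak solution of the $p$-Laplace equation.

**Step 3: the minimiser vanishes.** Let $V_\sigma$ be the field $V$ associated with $u_\sigma$. It is jointly measurable, because the derivatives involved are pointwise limits of derivatives of mollifications of $\theta_\sigma$. By (4.1), it is integrable over $\Sigma$ times any compact set. So
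$$\overline V=\int_\Sigma V_\sigma\,d\sigma$$
is a locally integrable vector field on $X$.

Naturality and $p$-homogeneity give $g^*V_\sigma=|j_g(\sigma)|^p\,V_{g^{-1}\sigma}$. Hence $\overline V$ is $\Gamma$-invariant. Integrating (4.2) over $\Sigma$, we obtain
$$c\,\|\theta\|^p\le-\int_X\langle\nabla(\chi^2),\overline V\rangle=-\int_{\mathcal F}\Big\langle\nabla\sum_{g\in\Gamma}\chi^2\circ g,\ \overline V\Big\rangle=0.$$
Thus $\theta=0$.

**Step 4: a fixed point.** By Step 3, there are $U_k\in\mathcal U$ with $\|dU_k\|\to0$. Let $f_k\in E$ be the average of $U_k$ over a fixed ball $B_0\subset X$. Then $g\cdot f_k$ is the average of $U_k$ over $gB_0$. Apply the Poincaré inequality on a ball containing $B_0\cup gB_0$, for each $\sigma$, and integrate over $\Sigma$. This gives $\|g\cdot f_k-f_k\|\to0$ for every $g$. So $b$ is a pointwise limit of coboundaries.

By Kostant's theorem, $\Gamma$ has property (T). By [BFGM, Theorem A], the representation on $E/E^{\pi(\Gamma)}$ therefore has no almost invariant vectors. Thus, for some finite generating set $F\subset\Gamma$ and some $\kappa>0$,
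$$\max_{g\in F}\|\pi(g)f-f\|\ge\kappa\operatorname{dist}(f,E^{\pi(\Gamma)})\qquad(f\in E).$$
So the space of coboundaries is closed. Hence $b$ is a coboundary, and $\Gamma$ has a fixed point.

### 4.3. Conclusion

Since $\Gamma$ is cocompact, a $\Gamma$-fixed point has a bounded $\mathrm{Sp}(n,1)$-orbit. So all $L^p$-actions of $\mathrm{Sp}(n,1)$ are bounded when $p<P_n$ is close to $P_n$.

We finish with two theorems of Marrakchi and de la Salle [MS]:

* An unbounded $L^p$-action yields an unbounded $L^q$-action for every $q\ge p$.
* The constants $p_G$ and $p'_G$ of a connected semisimple Lie group equal those of each of its lattices.

They allow complex scalars, which makes no difference. Real actions can be complexified. By Banach–Lamperti, a complex action with $p\ne2$ embeds, up to scale, in a real action on $L^p(\Sigma\times S^1)$ via $f\mapsto\operatorname{Re}(zf(\sigma))$.

The first theorem extends boundedness to all $p<P_n$, and the second extends it to all lattices. The upper bound $p_G\le p'_G\le4n+2$ follows from [CTV], or from Theorem A(b). Together with (3.6), this proves Theorem B. ∎

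## References

* [BFGM] U. Bader, A. Furman, T. Gelander, N. Monod, *Property (T) and rigidity for actions on Banach spaces*, Acta Math. 198 (2007).
* [BK] M. Bonk, B. Kleiner, *Rigidity for quasi-Möbius group actions*, J. Differential Geom. 61 (2002).
* [BS] M. Bonk, O. Schramm, *Embeddings of Gromov hyperbolic spaces*, Geom. Funct. Anal. 10 (2000).
* [Bou] M. Bourdon, *Cohomologie et actions isométriques propres sur les espaces $L_p$*, in Geometry, Topology, and Dynamics in Negative Curvature, Cambridge Univ. Press, 2016.
* [Bow] B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).
* [CaD] C. Cave, D. Dreesen, *Embeddings of locally compact hyperbolic groups into $L_p$-spaces*, arXiv:1303.4250.
* [CD] I. Chatterji, F. Dahmani, *Proper actions on $\ell^p$ spaces for relatively hyperbolic groups*, arXiv:1801.08047.
* [CDHL] I. Chatterji, F. Dahmani, T. Haettel, J. Lécureux, *Tangent bundles of hyperbolic spaces and proper affine actions on $L^p$ spaces*, arXiv:1901.07462.
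* [Co] K. Corlette, *Archimedean superrigidity and hyperbolic geometry*, Ann. of Math. 135 (1992).
* [CTV] Y. de Cornulier, R. Tessera, A. Valette, *Isometric group actions on Banach spaces and representations vanishing at infinity*, Transform. Groups 13 (2008).
* [Fr] A. H. Frink, *Distance functions and the metrization problem*, Bull. Amer. Math. Soc. 43 (1937).
* [GZ] C. Gartland, T. Zheng, *Uniformly Lipschitz hyperbolic group actions on $\ell^p$*, arXiv:2609.30583.
* [MS] A. Marrakchi, M. de la Salle, *Isometric actions on $L_p$-spaces: dependence on the value of $p$*, Compos. Math. 159 (2023); arXiv:2001.02490.
* [Ni] B. Nica, *Proper isometric actions of hyperbolic groups on $L^p$-spaces*, Compos. Math. 149 (2013).
* [NS] B. Nica, J. Špakula, *Strong hyperbolicity*, Groups Geom. Dyn. 10 (2016).
* [Pa] P. Pansu, *Cohomologie $L^p$ des variétés à courbure négative, cas du degré 1*, Rend. Sem. Mat. Univ. Politec. Torino, special issue (1989).
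* [To] P. Tolksdorf, *Regularity for a more general class of quasilinear elliptic equations*, J. Differential Equations 51 (1984).
* [Yu] G. Yu, *Hyperbolic groups admit proper affine isometric actions on $\ell^p$-spaces*, Geom. Funct. Anal. 15 (2005).
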